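# No small tiles: Ruziewicz's problem for convex tiles, earth maps, and a Hurwitz bound for tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sphere cannot be tiled by arbitrarily small congruent convex sets. This settles the convex case of Problem 60 of the Scottish Book. The same holds for any bounded number of polygonal shapes with boundedly many sides, with no convexity or edge-to-edge assumption. We also prove that every large edge-to-edge tiling by such shapes consists almost entirely of time zones of earth map tilings. Finally, we treat a single tile with any number of sides. On the sphere, the number of tiles is bounded in terms of the smallest angle. On a closed hyperbolic surface, it is at most an absolute constant times the absolute value of the Euler characteristic.

## 1. Introduction

In Problem 60 of the Scottish Book [16], Ruziewicz asked whether the sphere can be divided into congruent connected regions of arbitrarily small diameter. The first case of his question concerns polygons; see also [5, Problem C8]. Small *area* is easy to achieve with thin lunes.

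Classifications of edge-to-edge spherical tilings suggest a negative answer. They repeatedly produce finitely many sporadic tilings, together with infinite "earth map" families built from strips running from pole to pole. A recent example is the classification of tilings by kites and regular polygons by Barish, Cheng and Luk [2]. We prove general theorems that account for this pattern, without using any classification.

### Conventions

All surfaces have curvature $1$ or $-1$. A *tile* is a closed topological disc bounded by finitely many regular $C^2$ arcs, with all interior angles in $(0,2\pi)$. Its *corners* are the boundary points where the angle is not $\pi$. It is a *polygon* if the arcs are geodesic.

A *tiling* is a locally finite cover by tiles with disjoint interiors. Its *prototiles* are the congruence classes of its tiles, with reflections allowed. It is *monohedral* if there is one prototile. Its *complexity* is the total number of corners of its prototiles. It is *edge-to-edge* if no corner of a tile lies in the interior of a side of another.

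### Results

**Theorem 1.** *For every $n$ there is $\varepsilon(n)>0$ such that every tiling of the sphere by polygons, of complexity at most $n$, has a tile of diameter at least $\varepsilon(n)$. The same holds for monohedral tilings by a curved tile with at most $n$ corners.*

A *time zone* is a finite family $Z$ of spherical polygons, with disjoint interiors and meeting edge to edge, whose counterclockwise boundaries add up to $\gamma-g\gamma$ as a sum of oriented edges. Here $\gamma$ is a simple polygonal path between two antipodal points, and $g\ne \mathrm{id}$ is a rotation fixing these points. The *angle* of $Z$ is the counterclockwise angle $\theta\in(0,2\pi)$ of $g$ about the initial point of $\gamma$. If $\theta=2\pi/d$, then $d$ rotated copies of $Z$ tile the sphere (see §5). This is an *earth map tiling*.

**Theorem 2.** *For every $n$ and $\eta>0$ there is $C$ with the following property. Every edge-to-edge tiling of the sphere by $N\ge C$ polygons, of complexity at most $n$, contains time zones, no two sharing a tile, such that:*

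1. *each has at most $C$ tiles, and its path $\gamma$ has at most $C$ edges;*
2. *together they contain at least $(1-\eta)N$ tiles;*
3. *each can be realised, with the same combinatorics and with congruent tiles remaining congruent, with angle $2\pi/d$ for every sufficiently large $d$.*

In particular, for each $n$, only finitely many combinatorial types of such tilings contain no time zone. The theorem applies to kites and equilateral triangles, the case left open in [2]. It applies uniformly in $m$ to kites and regular $m$-gons, once each $m$-gon is cut into $m$ isosceles triangles.

The remaining results place no bound on the number of corners.

**Theorem 3.** *If $N\ge3$ congruent tiles tile the sphere, then the tile has a corner of angle less than $10^{100}\cdot 4\pi/N$.*

Lunes show that the order $1/N$ is sharp.

**Corollary 4.** *If the sphere is tiled by congruent convex sets, then their diameter exceeds $10^{-50}$.*

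A tiling of a closed hyperbolic surface $\mathbb H^2/\Gamma$ means a $\Gamma$-invariant tiling of $\mathbb H^2$, with tiles and vertices counted modulo $\Gamma$.

**Theorem 5.** *A monohedral tiling of a closed hyperbolic surface of Euler characteristic $\chi$ has at most $10^{200}|\chi|$ tiles. Equivalently, the tile has area at least $2\pi\cdot10^{-200}$.*

The constants have not been optimised.

### Previous work

Edge-to-edge tilings of the sphere by congruent polygons, with vertex degrees at least $3$, have been classified in a long series of papers; see [18, 4] and the references in [2]. For those tilings, a negative answer to Ruziewicz's question can be read off from the list. Side-to-side tilings by congruent curvilinear triangles are classified in [9].

Without the edge-to-edge assumption, the classification is incomplete even for triangles. Known cases include isosceles triangles [6], triangles with an irrational angle [3], and regular polygons [1]. For several prototiles, the known classifications concern specific shapes. I know of no earlier diameter bound for general convex tiles, and no earlier general form of Theorem 2.

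Theorem 5 is classical when the tile is a fundamental domain of a group. In that case Hurwitz and Siegel give the sharp area bound $\pi/42$, with reflections allowed [17]. For edge-to-edge tilings by $n$-gons with $n\ge7$ and vertex degrees at least $3$, a bound follows from Euler's formula [13, 14]. Compactness is essential, since $\mathbb H^2$ itself has monohedral tilings with tiles of arbitrarily small area [15].

In §6 we multiply all angles by an integer modulo $2\pi$. This is in the spirit of Laczkovich's conjugate tilings [10]. The arithmetic argument that follows it is related to work of Hensley, Lagarias–Ziegler and Lawrence on lattice points in simplices [7, 11, 12].

## 2. Angles and areas

A *vertex* of a tiling is a point that is a corner of some tile. The tangent wedges of the tiles at a vertex fill the tangent plane without overlap, so their angles sum to $2\pi$. These wedges are corners, apart from at most one *flat* wedge of angle $\pi$.

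If the surface has curvature $\kappa=\pm1$, every tile $T$ considered in this paper satisfies
$$
\kappa\,\operatorname{area}(T)=2\pi+\sum_{\text{corners of }T}(\alpha-\pi). \tag{1}
$$
For polygons this is the Gauss–Bonnet formula. For a curved tile, that formula has an extra term, the integral of geodesic curvature along the sides. Away from the vertices, each boundary arc belongs to exactly two tiles and contributes opposite amounts to them. So the extra terms sum to zero over the tiling. In a monohedral tiling they are all equal, and hence they vanish.

## 3. Sequences of tilings of bounded complexity

Let $\mathcal T_1,\mathcal T_2,\dots$ be tilings of the sphere as in Theorem 1, of complexity at most $n$, with $N_m\to\infty$ tiles. We pass to subsequences freely.

We may assume that the number of prototiles, and the number of corners of each, do not depend on $m$. Index the prototiles by $j$ and all their corners by $i$, with cyclic orders independent of $m$. Write $a_j^m$ and $\alpha_i^m$ for the areas and angles in $\mathcal T_m$.

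For each tile, fix an isometry from its prototile onto it. This gives each corner of the tile a *label* $i$. It also gives the tile a *sign*, recording whether the isometry preserves orientation.

The *type* of a vertex is the vector listing its number $v_0$ of flat wedges and its number $v_i$ of corners with each label $i$. Thus
$$
v_0\pi+\sum_i v_i\alpha_i^m=2\pi. \tag{2}
$$
By a diagonal argument, we may assume that each vector occurs as a type either in finitely many of the $\mathcal T_m$ or in all but finitely many. Let $\mathcal V$ be the set of vectors of the second kind.

Any two members of $\mathcal V$ satisfy (2) for a common $m$. So no member is coordinatewise at most another. By Dickson's lemma, which says that every antichain in $\mathbb N^k$ is finite, $\mathcal V$ is finite. After discarding initial terms, every type in $\mathcal V$ occurs in every $\mathcal T_m$.

Call a vertex *ordinary* if its type is in $\mathcal V$, and a *pole* otherwise. We have two facts.

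- **(A)** At an ordinary vertex of any of the tilings, the sum of $\alpha_i^l-\alpha_i^m$ over its corners is zero, for all $l,m$.
- **(B)** The least number of corners at a pole of $\mathcal T_m$ tends to infinity. Hence $\mathcal T_m$ has $o(N_m)$ poles.

Let $N_j^m$ be the number of tiles of class $j$, and let $F_i^m$ be the number of corners with label $i$ lying at poles. We may assume that
$$
N_j^m/N_m\to p_j,\qquad F_i^m/N_m\to f_i .
$$
Then $\sum_j p_j=1$. These limiting frequencies satisfy an exact identity at every finite stage.

**Lemma 6.** *For every $m$, we have $\sum_j p_ja_j^m=\sum_i f_i\alpha_i^m$.*

*Proof.* Fix $m$, and sum $\alpha_i^m-\alpha_i^l$ over all corners of all tiles of $\mathcal T_l$. Group the terms first by tiles, using (1), and then by vertices, using (A). This gives
$$
\sum_j N_j^l a_j^m-4\pi=\sum_iF_i^l\alpha_i^m-\sum_iF_i^l\alpha_i^l .
$$
The last sum is at most $2\pi$ times the number of poles of $\mathcal T_l$, so it is $o(N_l)$. Divide by $N_l$ and let $l\to\infty$. ∎

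Call two tiles *linked* if both have a corner at the same ordinary vertex. The *depth* of a tile is the least number of links needed to reach a tile with a corner at a pole. It is infinite if no such tile can be reached.

**Lemma 7.** *There is $c>0$ such that, for all $m$ and all integers $R\ge1$, the number of tiles of $\mathcal T_m$ of depth at least $R$ is at most*
$$
\frac{4\pi}{c}+\frac{2\pi nN_m}{cR}.
$$

*Proof.* Put $c=\min_j a_j^1$. For $r\ge1$, let $U_r$ be the set of tiles of depth at least $r$, and let $u_r=|U_r|$. Sum $\alpha_i^1-\alpha_i^m$ over the corners of the tiles in $U_r$. By (1), the sum is at least $cu_r-4\pi$.

All these corners lie at ordinary vertices. By (A), a vertex whose corners all belong to $U_r$ contributes zero. At any other vertex, the corners belonging to $U_r$ lie on tiles of depth exactly $r$, and each contributes less than $2\pi$. Therefore
$$
cu_r-4\pi\le 2\pi n\,(u_r-u_{r+1}).
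$$
Sum over $1\le r\le R$ and use $u_r\ge u_R$. ∎

## 4. Proof of Theorem 1

We use Hopf's chord theorem [8]: if a compact connected subset of the plane contains two points differing by $kv$, where $k$ is a positive integer, then it contains two points differing by $v$.

**Lemma 8.** *Let a tile $T$ lie within distance $r$ of a point $P$ of the sphere. Let $g$ be the rotation about $P$ through $\theta\in(0,2\pi)$. If $T$ and $gT$ have disjoint interiors, then $\operatorname{area}(T)\le\theta r^2/2$.*

*Proof.* The interior of $T$ contains neither fixed point of $g$. Use as coordinates the longitude $\varphi$ about $P$ and $t=1-\cos(\text{distance to }P)$. The area element is $d\varphi\,dt$.

The interior of $T$ is simply connected, so it lifts to a connected open set $W\subset\mathbb R\times(0,r^2/2]$. No two points of $W$ differ by $(\theta,0)$. By Hopf's theorem, applied to arcs in $W$, no two differ by $(k\theta,0)$ for an integer $k\ge1$. Thus every horizontal slice of $W$ injects into $\mathbb R/\theta\mathbb Z$, and so has length at most $\theta$. ∎

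Suppose Theorem 1 fails. Then there are tilings $\mathcal T_m$ of complexity at most $n$ whose tiles have diameter at most $\varepsilon_m\to0$. In particular $N_m\to\infty$, so §3 applies. We shall find two tiles that contradict Lemma 8.

**Step 1: almost all angles at poles are small compared with a fixed multiple of one tile's area.** Passing to a subsequence, we may assume that a fixed class $j_0$ has the largest area among the classes with $p_j>0$. Write $a_m=a^m_{j_0}$.

By Lemma 6, some $f_i$ is positive. Let $f$ be the least positive $f_i$. Call a wedge at a pole *thin* if it is a corner whose label has $f_i>0$. Lemma 6 gives $\sum_i f_i\alpha_i^m\le a_m$, so
$$
\text{every thin wedge has angle at most } a_m/f. \tag{3}
$$
By (B) and the definition of $f_i$, only $o(N_m)$ wedges at poles are not thin.

**Step 2: many tiles have the same position relative to a corner at a pole.** By Lemma 7, there is a fixed $R$ such that, for large $m$, at least $p_{j_0}N_m/2$ tiles of class $j_0$ have depth less than $R$.

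For each such tile $T$, choose a sequence of linked tiles $T_0,\dots,T_r=T$ with $r<R$. Also choose a *starting corner* of $T_0$ at a pole, and an ordinary vertex for each link. The *itinerary* of $T$ records:

- the label of the starting corner and the signs of $T_0,\dots,T_r$;
- for each link, the counterclockwise list of labels and flat wedges around its vertex, beginning at $T_{k-1}$ and with the position of $T_k$ indicated.

The number of possible itineraries is bounded independently of $m$.

A tile is determined by its sign together with the position, label and tangent wedge of one of its corners. Hence the starting corner and the itinerary determine $T$. Moreover, if two tiles have the same itinerary and a rotation carries the starting wedge of one to that of the other, then it carries the first tile to the second.

It follows that, for a fixed $\beta>0$ and all large $m$, at least $\beta N_m$ tiles of class $j_0$ have the same itinerary. Their starting corners are distinct. Call these corners *marked*.

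**Step 3: two marked corners are close.** Put $L=\lceil 2n/\beta\rceil$. Around each pole, divide the wedges into blocks of $L$ consecutive wedges and a remainder of fewer than $L$. Discard the remainders, and discard every block containing a wedge that is not thin. This discards $o(N_m)$ wedges.

At most $nN_m/L\le\beta N_m/2$ blocks remain. So, for large $m$, some remaining block contains two marked corners.

By (3), these two corners differ by a rotation about their pole through an angle $0<\theta\le La_m/f$. By Step 2, this rotation carries a tile $T$ of class $j_0$ to a different tile. Since $T$ lies within distance $R\varepsilon_m$ of the pole, Lemma 8 gives
$$
a_m\le \frac{La_m}{f}\cdot\frac{R^2\varepsilon_m^2}{2}.
$$
Here $L,R,f$ are fixed and $\varepsilon_m\to0$, so this is impossible for large $m$. ∎

## 5. Proof of Theorem 2

We use the fact that an integer combination of spherical polygons with zero boundary covers the sphere with constant multiplicity.

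It follows that a time zone $Z$ of angle $\theta$ has area $2\theta$. Indeed, let $\mu$ be a meridian with the same endpoints as $\gamma$, and write $\gamma-\mu=\partial D$ for an integer combination $D$ of polygons. Then $Z-(D-gD)$ has the same boundary as a lune of angle $\theta$. So $\operatorname{area}(Z)\equiv2\theta \pmod{4\pi}$, which forces equality.

If $\theta=2\pi/d$, then $Z+gZ+\dots+g^{d-1}Z$ has zero boundary and area $4\pi$. It is therefore a tiling, as claimed in §1.

We first prove parts 1 and 2. Suppose they fail for some $n$ and $\eta$. Take a counterexample $\mathcal T_m$ for each $C=m$ and apply §3. Before discarding the initial terms, pass to a subsequence in which the pattern of equalities among the side lengths of the prototiles is constant. It suffices to find, for all large $m$, time zones as in parts 1 and 2 with bounds independent of $m$.

**Step 1: for some $R$ and all large $m$, every vertex is within $R$ edges of a pole.**

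Otherwise there are vertices whose edge distance from the poles tends to infinity. Ordinary vertices have bounded degree, and $N_m\to\infty$. So a subsequence of the labelled combinatorial neighbourhoods of these vertices converges to an infinite connected polygonal surface without boundary. All its vertex types lie in $\mathcal V$.

Build this surface from the prototiles of $\mathcal T_1$. Glued sides have equal lengths, and all angle sums are $2\pi$. The result is a surface of constant curvature $1$. It is complete, because it has only finitely many local configurations. By Bonnet's theorem it is compact, which is impossible since its area is infinite.

**Step 2: a forest and its dual.**

Let $b=o(N_m)$ be the number of poles. Join each ordinary vertex to a neighbour that is closer to the set of poles. This gives a spanning forest $F$ with $b$ trees, each rooted at a pole and of height at most $R$.

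Let $G$ be the graph whose nodes are the tiles and whose edges are dual to the edges not in $F$. It is connected, because $F$ has no cycle. Its degrees are at most $n$. By Euler's formula it has $N_m+b-2$ edges.

For an oriented edge $e$ of the tiling, let $\gamma(e)$ be the path that runs in $F$ from a root to the tail of $e$, along $e$, and then in $F$ to a root. If $e\in F$, this path is zero as a chain. The added tree paths cancel around any cycle. So every set $Z$ of tiles satisfies
$$
\partial Z=\sum\gamma(e), \tag{4}
$$
where the sum runs over the edges of $G$ leaving $Z$, each oriented with $Z$ on its left.

For $e\notin F$, the *shape* of $\gamma(e)$ is its sequence of edge lengths and left-hand angles. The path has at most $2R+1$ edges, and its interior vertices are ordinary. So each $\mathcal T_m$ has at most $K$ shapes, with $K$ independent of $m$. Two paths of the same shape differ by a rotation of the sphere.

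**Step 3: a path of bridges in $G$ has at most $K$ edges.**

For an oriented edge $e$ that is a bridge of $G$, let $Z(e)$ be the union of the tiles in the component of $G-e$ on its left. By (4), $\partial Z(e)=\gamma(e)$. A nonempty proper union of tiles is determined by its oriented boundary. So bridges whose paths have the same shape give congruent regions.

Along a path of bridges, consistently oriented, the regions $Z(e)$ are strictly nested. Their areas differ, so the shapes are all distinct.

**Step 4: most tiles lie along chains.**

By Step 3, $G$ is not a tree when $m$ is large. Repeatedly delete nodes of degree one, and call the remaining graph the *core*. The *cluster* of a core node consists of that node and the deleted trees attached to it. By Step 3, a cluster has at most $M=(n+1)^K$ tiles.

The core has minimum degree at least $2$, and its degrees satisfy $\sum(\deg-2)=2(b-2)$. Remove its nodes of degree at least $3$, or one arbitrary node if there are none. This removes at most $2b$ nodes and leaves at most $3b$ paths, which we call *chains*.

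**Step 5: chains contain time zones.**

Let $T_1,\dots,T_\ell$ be a chain, and let $e_{i-1},e_i$ be the two core edges at $T_i$. Orient them so that $T_i$ lies to the left of $e_{i-1}$ and to the right of $e_i$. For $i<j$, let $Z_{ij}$ be the union of the clusters of $T_{i+1},\dots,T_j$. By (4),
$$
\partial Z_{ij}=\gamma(e_i)-\gamma(e_j). \tag{5}
$$
Consequently all the paths $\gamma(e_i)$ have the same boundary.

If that boundary is zero, each $e_i$ has both ends in one tree of $F$. Then $F+e_i$ contains a cycle, so $e_i$ is a bridge of $G$. Step 3 gives $\ell<K$, and we discard the chain.

Otherwise all the $\gamma(e_i)$ are simple paths from one pole $P$ to another pole $Q$. Suppose $\gamma(e_i)$ and $\gamma(e_j)$ have the same shape, with $i<j$. The rotation carrying the first to the second fixes $P$ and $Q$. It is not the identity, since the two paths differ. Hence $Q=-P$, and by (5) the set $Z_{ij}$ is a time zone.

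Fix an integer $L$ and scan the chain, starting at $i=0$. If the shape of $\gamma(e_i)$ recurs at an index $j$ with $i<j\le i+L$, select $Z_{ij}$ and move to $j$. Otherwise discard the cluster of $T_{i+1}$ and move to $i+1$. Two indices of the same shape at which we discard must differ by more than $L$. So we discard at most $K(\ell/L+1)$ clusters from this chain.

The selected time zones share no tiles. Each has at most $LM$ tiles and a path of at most $2R+1$ edges. They omit at most
$$
M\,(2b+3bK+KN_m/L)=MKN_m/L+o(N_m)
$$
tiles. Taking $L>2MK/\eta$ gives the required contradiction. This proves parts 1 and 2.

**Step 6: part 3.**

Apply parts 1 and 2 with $\eta/2$, obtaining a constant $C$. The time zones obtained have finitely many possible types, where a type is the labelled plane graph formed by the tiles and the two boundary paths.

Describe each edge by its endpoints and midpoint. The existence of a time zone of a given type and angle $\theta$, with equally labelled tiles congruent, is then a first-order condition over the reals on $(\cos\theta,\sin\theta)$. By the Tarski–Seidenberg theorem, the realisable angles for each type form a finite union of points and intervals.

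Choose $\theta_0>0$ so that each of these finitely many sets either contains $(0,\theta_0)$ or is disjoint from it. Every selected time zone of angle less than $\theta_0$ then satisfies part 3. By area, at most $2\pi/\theta_0$ selected time zones have angle at least $\theta_0$. Discarding them loses at most $2\pi C/\theta_0$ tiles, which is less than $\eta N/2$ for large $N$. Enlarge $C$ accordingly. ∎

## 6. One tile with arbitrarily many corners

Consider a monohedral tiling, with $N$ tiles, of the sphere or of a closed hyperbolic surface. Put $\sigma=\chi/N$, so that the tile has area $2\pi|\sigma|$. In this section angles are measured in full turns. They lie in $(0,1)$ and sum to $1$ at each vertex.

### 6.1. Reduction to at most six angles

Repeatedly delete two corners with angles $t$ and $1-t$ from the list of corners of the prototile, until no such pair remains. Let $x=(x_1,\dots,x_s)$ list the remaining angles. None of them is $1/2$. Define
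$$
\Lambda=\mathbb Z^s+\mathbb Zx,\qquad E(z)=1+\sum_{i=1}^s\bigl(z_i-\tfrac12\bigr).
$$
By (1), $E(x)=\sigma$. Call a vector *positive* if all its coordinates are positive.

**Lemma 9.** *We have $s\le6(1-\sigma)$. Moreover, $E(z)\ge\sigma$ for every positive $z\in\Lambda$.*

*Proof.* Let $d_v\ge2$ be the number of wedges at the vertex $v$, including any flat wedge. Let $B$ be the set of vertices with $d_v\ge3$. Summing (1) over the tiles gives
$$
\sum_{v\in B}(d_v-2)=2N(1-\sigma). \tag{6}
$$
Since $d_v\le3(d_v-2)$ on $B$, we get $\sum_{v\in B}d_v\le6N(1-\sigma)$.

Let $\phi:(0,1)\to\mathbb R$ be any function with $\phi(1-t)=-\phi(t)$. Sum its values over all wedges at all vertices. Flat wedges, deleted pairs of corners, and vertices with two wedges each contribute zero. Therefore
$$
N\sum_{i=1}^s\phi(x_i)=\sum_{v\in B}\ \sum_{\text{angles }t\text{ at }v}\phi(t). \tag{7}
$$

First let $\phi$ equal $1$ at each $x_i$, equal $-1$ at each $1-x_i$, and vanish elsewhere. Then (7) gives $Ns\le6N(1-\sigma)$.

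Next, let $\langle t\rangle$ denote the fractional part of $t$ if $t\notin\mathbb Z$, and $1/2$ if $t\in\mathbb Z$. For an integer $q$, take $\phi(t)=\langle qt\rangle-1/2$. At a vertex $v\in B$, the numbers $qt$ sum to the integer $q$. If they are not all integers, their fractional parts sum to a positive integer. If they are all integers, then $\sum\langle qt\rangle=d_v/2$. In both cases $\sum\langle qt\rangle\ge1$. So (7) and (6) give
$$
\sum_i\bigl(\langle qx_i\rangle-\tfrac12\bigr)\ge\frac1N\sum_{v\in B}\Bigl(1-\frac{d_v}2\Bigr)=\sigma-1 .
$$
A positive vector $z\equiv qx\pmod{\mathbb Z^s}$ has $z_i\ge\langle qx_i\rangle$ for all $i$. Hence $E(z)\ge\sigma$. ∎

### 6.2. A lattice move

We use this form of Minkowski's linear forms theorem. Given reals $t_1,\dots,t_b$ and $w_1,\dots,w_b\in(0,1)$, there is an integer $k$ with $1\le k\le1/\prod w_i$ such that each $kt_i$ is at distance less than $w_i$ from an integer.

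For a positive vector $z$ and $0\le b\le s$, write
$$
\Pi_b(z)=\prod_{i\le b}\frac{z_i}{10},\qquad \Pi_0(z)=1 .
$$

**Lemma 10.** *Suppose $s\le6$. Let $z\in\Lambda$ be positive with $E(z)\le1$, and put $\Pi=\Pi_b(z)$. Let $L\ge1$ be an integer such that*
$$
|E(z)|\le\frac{\Pi}{20L},\qquad z_i\le\frac{\Pi}{20L}\quad(i>b).
$$
*Then there are an integer $r$ with $2L\le r\le2L/\Pi$ and a vector $u\in\Lambda$ such that*
$$
|u_i|<z_i/10\quad(i\le b),\qquad u_i=rz_i\quad(i>b),\qquad E(z\pm u)=(1\pm r)E(z).
$$

*Proof.* We have $\sum z_i=E(z)-1+s/2\le3$. Minkowski's theorem gives $1\le k\le1/\Pi$ such that, with $r=2Lk$, each $rz_i$ with $i\le b$ is within less than $z_i/10$ of an integer. Obtain $u$ from $rz$ by subtracting these integers from the first $b$ coordinates.

Since $r$ is even, $\sum u_i-rE(z)$ is an integer. The first $b$ coordinates of $u$ have total absolute value at most $3/10$. Each other coordinate is at most $1/10$, and $r|E(z)|\le1/10$. So the integer has absolute value at most $9/10$ if $b\ge1$, and at most $7/10$ if $b=0$. It is therefore zero. ∎

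### 6.3. Proof of Theorem 5

Here $\sigma<0$. Suppose $|\sigma|<10^{-200}$. Lemma 9 gives $s\le6$.

Order the coordinates so that $x_1\ge\dots\ge x_s$. Let $b\ge0$ be the least index such that $b=s$ or $x_{b+1}\le\Pi_b(x)/20$. For $j<b$ we have $\Pi_{j+1}(x)>\Pi_j(x)^2/200$. Hence
$$
\Pi_b(x)\ge200^{1-2^b}\ge200^{-63}>10^{-150}.
$$
So Lemma 10 applies with $z=x$ and $L=1$. The vector $x+u\in\Lambda$ is positive, and
$$
E(x+u)=(1+r)\sigma<\sigma .
$$
This contradicts Lemma 9. Thus $|\chi|/N=|\sigma|\ge10^{-200}$. ∎

### 6.4. Proof of Theorem 3

Here $0<\sigma=2/N<1$. Lemma 9 gives $s\le5$. Also $s\ge1$, since $s=0$ would give $\sigma=E(x)=1$. By Lemma 9, $E$ is positive on all positive vectors of $\Lambda$.

Put $\lambda=10^{-100}$. We must show that $x_i<\sigma/\lambda$ for some $i$. Suppose instead that $\sigma\le\lambda x_i$ for all $i$.

*Claim.* For each $b=0,\dots,s$ there is a positive $z\in\Lambda$ such that, after reordering coordinates,
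$$
\Pi_b(z)\ge400^{1-2^b},\qquad E(z)\le\lambda,\qquad E(z)\le\lambda z_i\quad(i>b). \tag{8}
$$

For $b=0$, take $z=x$. Suppose (8) holds for some $b<s$, and put $\Pi=\Pi_b(z)$. Reorder the last $s-b$ coordinates so that $z_{b+1}$ is the largest of them.

If $z_{b+1}>\Pi/20$, then $\Pi_{b+1}(z)>\Pi^2/200$. So the same $z$ satisfies (8) for $b+1$.

Otherwise, apply Lemma 10 with $L=\lfloor\Pi/(20z_{b+1})\rfloor\ge1$. Its hypotheses hold because $0<E(z)\le z_{b+1}\le\Pi/(20L)$. The vector $z'=z+u$ is positive. The value of $E$ and the coordinates with $i>b$ have all been multiplied by $1+r$. Since $2L\le r\le2L/\Pi$,
$$
\Pi/20\le z'_{b+1}\le1/5 .
$$
Thus $E(z')\le\lambda z'_i$ for $i>b$, and in particular $E(z')\le\lambda$. Finally, since $b\le4$,
$$
\Pi_{b+1}(z')\ge(0.9)^b\,\Pi\cdot\frac{\Pi}{200}\ge\frac{\Pi^2}{400}.
$$
This proves the claim.

Now take $b=s$. Then $\Pi_s(z)\ge400^{-31}>10^{-81}$, so Lemma 10 applies with $L=1$. This time every coordinate satisfies $|u_i|<z_i/10$, so $z-u$ is positive. But
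$$
E(z-u)=(1-r)E(z)<0,
$$
which contradicts Lemma 9. ∎

### 6.5. Proof of Corollary 4

We may assume $N\ge3$. Fix a tile $T$. Each other tile is separated from $T$ by a great circle. Intersect the corresponding closed hemispheres containing $T$. The interior of this intersection meets no other tile, so the intersection equals $T$. Thus $T$ is a polygon.

By Theorem 3, $T$ has a corner of angle $\alpha<10^{100}\operatorname{area}(T)$, measured in radians. Let $\delta$ be the diameter of $T$. By convexity, $T$ lies in a sector of angle $\alpha$ and radius $\delta$ at this corner. Hence
$$
\operatorname{area}(T)\le\alpha(1-\cos\delta)<10^{100}\operatorname{area}(T)\,\delta^2/2 ,
$$
and so $\delta>10^{-50}$. ∎

## 7. What remains open

These results do not settle Ruziewicz's problem for all non-convex tiles. By Theorems 1 and 3, in any sequence of monohedral tilings by simple polygons with diameters tending to zero, the number of sides must tend to infinity. Each tile must also have a corner whose angle is at most an absolute constant times its area. I expect that no such sequence exists. Tiles with cusps or with merely rectifiable boundaries are not treated here.

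It would also be interesting to find the best constants in Corollary 4 and Theorem 5. In particular, is $\pi/42$ the least area of a monohedral tile of a closed hyperbolic surface?
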